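\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fr}{{\mathfrak r}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\newcommand{\gen}[1]{\langle #1\rangle}
\let\eps=\epsilon
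\let\al=\alpha
\let\la=\lambda
\let\Ga=\Gamma
\let\La=\Lambda

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\begin{document}

\title[Wilde's conjecture]{A proof of Wilde's conjecture\\ on zeros of characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove T.~Wilde's conjecture that an irreducible character $\chi$ of a finite
group $G$ vanishes on every element whose order does not divide $|G|/\chi(1)$,
together with its version relative to a normal subgroup. We start from the
reduction of Malle, Navarro and Tiep, and settle all the nearly simple groups
that they left open. The main step is a vanishing theorem for extensions of
characters of groups of Lie type, obtained by lifting them to a large field
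through the Glauberman correspondence.
\end{abstract}

\maketitle

\section{Introduction}

Let $\chi$ be an irreducible complex character of a finite group $G$. By a
classical theorem of R.~Brauer and C.~Nesbitt \cite[Thm~8.17]{Is}, if
$\chi(g)\ne0$ then every prime divisor of the order $o(g)$ of $g$ divides the
codegree $|G|/\chi(1)$. In 2006, T.~Wilde \cite{Wi06} conjectured that the same
is true of $o(g)$ itself. He proved this for solvable groups, observed it for
symmetric groups, and showed in general that $o(g)$ divides $(|G|/\chi(1))^2$.
We prove the conjecture for all finite groups.

\begin{thmA}
 Let $G$ be a finite group, $\chi\in\Irr(G)$ and $g\in G$. If $\chi(g)\ne0$,
 then $o(g)$ divides $|G|/\chi(1)$.
\end{thmA}

This is the case $N=1$ of the following result.

\begin{thmB}
 Let $N$ be a normal subgroup of a finite group $G$, and let $\chi\in\Irr(G)$
 lie over $\theta\in\Irr(N)$. If $g\in G$ and $\chi(g)\ne0$, then
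 $$o(gN)\quad\text{divides}\quad\frac{|G:N|\,\theta(1)}{\chi(1)}\,.$$
\end{thmB}

In particular, $o(gZ(G))$ divides $|G:Z(G)|/\chi(1)$ whenever $\chi(g)\ne0$.
\medskip

Our work rests on the recent paper \cite{MNT} of G.~Malle, G.~Navarro and
P.~H.~Tiep. They formulated Theorem~B and reduced it to nearly simple groups,
where it can be examined at each prime $\ell$ separately. They then settled the
alternating and sporadic groups, the groups of Lie type at the defining prime,
and many of the other cases. Apart from some special situations, three families
remained: groups of Lie type in odd characteristic at $\ell=2$, exceptional
groups at $\ell=3,5$, and $\PSL_n(\eps q)$ at the primes dividing $(n,q-\eps)$.
Their main tool is a bound for the exponent of a defect group, which they show
can fail in these families. One then needs to know where the extensions of a
character vanish on an outer coset. As they explain, a Curtis type formula for
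disconnected groups is within reach, but it is hard to compare the Lusztig
restriction of an extension with that of the original character.

We shall not need such a comparison. To an automorphism $\al$ of a group of Lie
type $\bG^F$ we attach an $F$-stable torus $\bS\le\bG$ (see
Section~\ref{sub:torus}). For the inner automorphism given by an element with
semisimple part $t$, this is the connected centre of $C_\bG(t)$.

\begin{thmC}
 Let $\bG$ be a simple algebraic group of simply connected type, with a
 Steinberg endomorphism $F$ such that $G=\bG^F$ is quasi-simple. Let
 $\al\in\Aut(G)$ and $\chi\in\Irr(G\rtimes\gen\al)$. If $\chi(\al)\ne0$, then
 the exponent of $\bS^F$ divides $|G|/\chi(1)$.
\end{thmC}

The idea is to regard $\chi$ as the Glauberman correspondent of a character
$\chi_f$ of $\bG^{F^f}\rtimes\gen\al$, for a large prime $f$. Over the larger
field $\bS$ acquires elements $z$ of large prime order, and a cohomological
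argument gives $\chi_f(\al z)=\chi_f(\al)\ne0$. Block theory at these new primes
then restricts the polynomial that gives the codegree of $\chi_f$, and the same
polynomial gives the codegree of $\chi$. A refinement using blocks with cyclic
defect groups (Theorem~\ref{thm:generic}) leads to Theorem~B, by an argument
that covers all non-defining primes at once.

Several ingredients come from elsewhere. The Glauberman correspondence for field
automorphisms was studied, for another purpose, by Hartley and Turull \cite{HT}
and by Geck \cite{Ge}. Lusztig restriction for disconnected groups is due to
Digne and Michel \cite{DM94}, and its use for field automorphisms, by restriction
of scalars, to Digne \cite{Di}. That large primes detect the cyclotomic factors
of degree polynomials is familiar from \cite{BMM}. Theorems~A and~B depend on
the classification of finite simple groups, and on the results of \cite{MNT}
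recalled in Theorem~\ref{thm:MNT}, some of which were obtained by computer.
\medskip

Section~\ref{sec:red} reduces Theorem~B to groups of Lie type and disposes of
elements of small order. Section~\ref{sec:formula} contains the cohomological
argument. Theorems~A, B and~C are proved in Section~\ref{sec:Lie}.

\section{Reduction to groups of Lie type}   \label{sec:red}

We follow the notation of \cite{Is} and \cite{Na98}. We often use that if
$N\unlhd G=N\gen g$, and $\chi\in\Irr(G)$ does not vanish at $g$, then $\chi_N$
is irreducible.

Call $(H,h,\chi)$ a \emph{nearly simple triple} if $L=[H,H]$ is quasi-simple,
$Z(H)=Z(L)$, $H=L\gen h$, and $\chi\in\Irr(H)$ is faithful with $\chi(h)\ne0$.
For such a triple and $N=Z(L)$, Theorem~B asserts that $o(hZ(L))$ divides
$|H:Z(L)|/\chi(1)$. After cancelling $|H:L|$, this says that
\begin{equation}   \label{eq:ns}
 |\gen{hZ(L)}\cap L/Z(L)|\quad\text{divides}\quad |L:Z(L)|/\chi(1).
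\end{equation}

\begin{thm}[Malle--Navarro--Tiep]   \label{thm:MNT}
 \leavevmode
 \begin{enumerate}[\rm(a)]
  \item If \eqref{eq:ns} holds for all nearly simple triples with
   $|H:Z(H)|\le n$, then Theorem~{\rm B} holds whenever $|G:N|\le n$.
  \item Condition \eqref{eq:ns} holds if $L/Z(L)$ is alternating, sporadic, the
   Tits group, of type $^2G_2$, or of Lie type with an exceptional Schur
   multiplier. If $L/Z(L)$ is of Lie type in characteristic~$p$, then
   \eqref{eq:ns} holds at the prime~$p$.
 \end{enumerate}
\end{thm}

Part (b) is \cite[Thm~D and Prop.~3.7]{MNT}. Part (a) is
\cite[Thm~2.2 and Lemma~2.4]{MNT}. The bound $n$ is not displayed there, but the
proofs give it. Indeed, the proof of their Theorem~2.2 is an induction on $|G:N|$
which invokes its hypothesis just once, in step~(5), for a group whose central
quotient is a section of $G/N$; and their Lemma~2.4 does not change the central
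quotient.

We shall also use the theorem of Kessar and Malle \cite{KM} that all irreducible
characters in a block with abelian defect groups have height zero. The next lemma
adapts to cosets the method of \cite[\S2]{Wi06}.

\begin{lem}   \label{lem:small}
 Let $(H,h,\chi)$ be a nearly simple triple and $\ell$ a prime. If $\ell^3$ does
 not divide $|\gen{hZ(L)}\cap L/Z(L)|$, then \eqref{eq:ns} holds at~$\ell$.
\end{lem}

\begin{proof}
Write $Z=Z(L)$, $c=|L:Z|/\chi(1)$ and $c_\ell=\ell^d$. Let $X$ be the set of
$y\in H$ for which $\ell^{d+1}$ divides $|\gen{yZ}\cap L/Z|$. If the assertion
fails, then $d\le1$ and $h\in X$. Set
$$w=\frac1{|L|}\sum_{y\in X\cap Lh}|\chi(y)|^2 .$$
The same sum taken over all of $Lh$ equals $1$, by \cite[Lemma~8.14]{Is}. So all
Galois conjugates of $w$ lie in $(0,1]$.

As $X$ is a union of $\ell$-sections, its characteristic function $1_X$ is such
that $|H|_\ell1_X$ is a combination of characters with algebraic integer
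coefficients \cite[Lemma~2.3]{Wi06}. Since
$w=\sum_{\la\in\Irr(H/L)}\overline{\la(h)}\,[\la\chi1_X,\chi]$, it follows that
$|H|_\ell w$ is an algebraic integer.

Let $y\in Lh$ with $\chi(y)\ne0$. Then $y^H=y^L$, so
$\omega(y)=|L:C_L(y)|\chi(y)/\chi(1)$ is an algebraic integer. Moreover
$C_{L/Z}(yZ)=C_L(y)/Z$, because $\chi$ is faithful. Hence
$$w=\sum_y|\omega(y)|^2\,\frac{|C_L(y):Z|}{c^2},$$
where $yZ$ runs over representatives of the $L/Z$-classes in $(X\cap Lh)/Z$ with
$\chi(y)\ne0$. Here $\ell^{d+1}$ divides $|C_L(y):Z|$ and $d+1\ge2d$, so every
term is $\ell$-integral. Thus $w$ is an algebraic integer, and therefore $w=1$.

Consequently some term is a unit at a chosen prime above $\ell$. For the
corresponding $y$, the value $\omega(y)$ is a unit and $C_L(y)/Z$ has a cyclic
Sylow $\ell$-subgroup, of order $\ell^{d+1}$. By \cite[Thm~4.4]{Na98}, a defect
group $D$ of the $\ell$-block of $\chi$ lies in $C_H(y)$. So $D\cap L$ is cyclic
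modulo $Z_\ell$, and hence abelian. It is a defect group of the block of $\chi_L$
\cite[Thm~9.26]{Na98}, whence $|D\cap L:Z_\ell|=\ell^d$ by \cite{KM}. But
$h_\ell$ is conjugate to an element of $D$ \cite[Cor.~5.9]{Na98}, which
contradicts $h\in X$.
\end{proof}

\section{A character identity for disconnected groups}   \label{sec:formula}

All algebraic groups are over $\overline\FF_p$. For an element $y$ of finite order
we write $y_p$ and $y_{p'}$ for its $p$-part and $p'$-part. Step~(1) below is a
special case of the character formula of \cite{DM94}; we give a direct proof.

\begin{prop}   \label{prop:translate}
 Let $\bH$ be connected reductive with Weyl group $W$ and Steinberg
 endomorphism~$F$. Let $\al$ be an algebraic automorphism of $\bH$ of finite order
 that commutes with~$F$. Let $\bM\bU$ be a Levi decomposition of a parabolic
 subgroup, with $\bM$ stable under $F$ and $\al$, with $\bU$ stable under $\al$,
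 and with $C_\bU(\al_{p'})=1$.

 Let $\chi\in\Irr(\bH^F\rtimes\gen\al)$ with $\chi(\al)\ne0$, and let $r>|W|+1$ be
 a prime, not dividing $p\cdot o(\al)$, for which $\chi$ is $r$-rational. Then
 $\chi(\al z)=\chi(\al)$ for every $r$-element $z\in Z(\bM)^F$ fixed by~$\al$.
\end{prop}

\begin{proof}
Put $H=\bH^F$. The pairs $(\gamma,m)\in H\gen\al\times\bM^F\gen\al$ with
$\gamma m^{-1}\in H$ form a group, which acts on
$$Y=\{y\bU\in\bH/\bU\mid y^{-1}F(y)\in\bU\,F(\bU)\}$$
by $y\bU\mapsto\gamma ym^{-1}\bU$. Let $V$ afford $\chi$, over the coefficient
field of the \'etale cohomology. Then $E^i=\Hom_H(V,H^i_c(Y))$ is a module for
$\bM^F\gen\al$.
\smallskip

(1) Let $m$ be $\al^{-1}$ or $(\al z)^{-1}$. We claim that
\begin{equation}   \label{eq:curtis}
 \sum_i(-1)^i\Tr(m\mid E^i)=\chi(m^{-1}).
\end{equation}
Since $\al\in\gen m$, the element $t=m_{p'}$ has no non-trivial fixed point on
$\bU$ or on $F(\bU)$. These groups are locally finite, so
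$u\mapsto({}^tu)^{-1}u$ is a bijection on each of $\bU$, $F(\bU)$ and
$\bU\cap F(\bU)$. It follows that $\bU t$ is a regular $\bU$-orbit under
conjugation. It also follows that $t$ centralises no element $u_1u_2\ne1$ with
$u_1\in\bU$, $u_2\in F(\bU)$. For otherwise
$({}^tu_1)^{-1}u_1\in\bU\cap F(\bU)$, whence $u_1\in\bU\cap F(\bU)$, and then
$u_1u_2$ is a fixed point in $F(\bU)$.

Let $\gamma\in Hm$. A coset fixed by $(\gamma_{p'},t)$ thus has a unique
representative $y$ with $y^{-1}\gamma_{p'}y=t$. Then $y^{-1}F(y)$ centralises
$t$, so the coset lies in $Y$ exactly when $y\in H$. The fixed point set of
$(\gamma_{p'},t)$ on $Y$ is therefore finite, and by \cite[Thm~3.2]{DL} the
Lefschetz number of $(\gamma,m)$ on $Y$ is the number of fixed points of
$(\gamma_p,m_p)$ on this set. That number is $|\{y\in H\mid y^{-1}\gamma y=m\}|$.
Multiplying by $\chi(\gamma^{-1})$ and averaging over $\gamma\in Hm$
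gives~\eqref{eq:curtis}.
\smallskip

(2) It remains to show that $z$ acts trivially on each $E^i$. Say that a pair
$(\bT,\la)$, with $\bT\le\bH$ an $F$-stable maximal torus and
$\la\in\Irr(\bT^F)$, \emph{sees} $\chi$ if the irreducible character $\chi_H$
occurs in the $\la$-part of some cohomology group of a Deligne--Lusztig variety
for~$\bT$. By \cite[Thm~6.2]{DL}, all such pairs are geometrically conjugate. In
particular, the characters $\la$ all have the same order.

This order is prime to $r$. To see this, choose $(\bT,\la)$ with
$[\chi_H,R_\bT^\bH(\la)]\ne0$. As $\chi$ is $r$-rational, we may replace $\la$ by
its image under any Galois automorphism fixing the $r'$-roots of unity. If $r$
divided $o(\la)$, this would give at least $r-1>|W|$ geometrically conjugate
characters of $\bT^F$, which is impossible.

Now let $\psi$ be an irreducible $\bM^F$-constituent of $E^i$. The dual of $\psi$
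occurs in the cohomology of a Deligne--Lusztig variety of $\bM$ for some pair
$(\bT,\la)$. By transitivity of these varieties and the K\"unneth formula (see
the proof of \cite[Prop.~11.5]{DM91}), this pair sees $\chi$. Since $z$ is
central in $\bM^F$, it acts in $\psi$ by the scalar $\la(z)^{\pm1}=1$.
\end{proof}

\section{Nearly simple groups of Lie type}   \label{sec:Lie}

In this section $\bG$ is simple of simply connected type with Weyl group $W$, and
$F$ is a Steinberg endomorphism such that $G=\bG^F$ is quasi-simple. We let $q$ be
the absolute value of the eigenvalues of $F$ on the character group of an
$F$-stable torus. We fix $\al\in\Aut(G)$, and put $\Ga=G\rtimes\gen\al$ and
$Z=Z(G)$.

\subsection{Tori and codegree polynomials}   \label{sub:torus}

Consider the group of abstract automorphisms of $\bG$ generated by its bijective
endomorphisms. Each automorphism of $G$ extends to an element of this group that
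commutes with $F$, and the extension is unique up to powers of $F$
\cite[Thm~2.5.4, Lemma~2.5.7]{GLS}. Let $A$ be generated by $F$ and an extension
of $\al$, so that $A/\gen F=\gen\al$. The algebraic automorphisms in the abelian
group $A$ form a finite cyclic subgroup $\gen\tau$ with infinite cyclic quotient.
Thus
$$A=\gen{F_0}\times\gen\tau,\qquad F=F_0^a\tau^j,$$
for a Steinberg endomorphism $F_0$ and integers $a\ge1$ and $j$. The group
$\bC=C_\bG(\tau_{p'})$ is connected reductive \cite[Thm~8.2]{St}. We define
$$\bS=\big(Z^\circ(\bC)^\tau\big)^\circ .$$
This torus is $A$-stable, it is fixed pointwise by $\tau$, and
$\bC\le C_\bG(\bS)$.

For an $F$-stable torus $\bT$, let $\La(\bT)$ be the \emph{set} of eigenvalues of
$q^{-1}F$ on its complexified character group. It consists of roots of unity, is
closed under inversion, is invariant under isogenies, and contains $\La(\bT')$
for each $F$-stable subtorus $\bT'$. Put
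$$\mu(\bT)=\prod_{\zeta\in\La(\bT)}(q-\zeta).$$
Up to sign, this is the value at $1$ of the minimal polynomial of $F$ on the
character group. So $\mu(\bT)$ is an integer divisible by the exponent
of~$\bT^F$.

Let $\bM$ be $\bG$ or an $F$-stable Levi subgroup. We use the following
consequence of Lusztig's Jordan decomposition \cite{Lu} and of the known degrees
of unipotent characters (see \cite[\S2.3, \S2.6 and Ch.~4]{GM}). There is a finite
set $\cC(\bM)$ of real polynomials
\begin{equation}   \label{eq:poly}
 c(X)=c_0\,X^i\prod_k(X-\zeta_k),
\end{equation}
with $c_0>0$ an algebraic integer and the $\zeta_k$ roots of unity, having this
property: for all $f\equiv1$ modulo a suitable integer, the codegree of each
irreducible character of $\bM^{F^f}$ is $c(q^f)$ for some $c\in\cC(\bM)$. For
these $f$, the order of $\bM^{F^f}$ is also the value at $q^f$ of a fixed
polynomial.

For $G=\SL_n(\eps q)$, where $\eps=\pm1$ and $\SL_n(-q)$ is the special unitary
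group, the hook formula \cite[Prop.~4.3.1]{GM} and Clifford theory allow us to
take all members of $\cC(\bG)$ of the form
\begin{equation}   \label{eq:hook}
 \frac{c_0\,X^i}{X-\eps}\prod_{k=1}^{t}(X^{h_k}-\eps^{h_k}).
\end{equation}
Here $c_0,t,h_k$ are positive integers, and $h_1=n$ if $t=1$.

\subsection{Passing to a larger field}

\begin{thm}   \label{thm:generic}
 Let $\chi\in\Irr(\Ga)$ with $\chi(\al)\ne0$. Then there is $c\in\cC(\bG)$ with
 $c(q)=|G|/\chi(1)$ such that the following hold.
 \begin{enumerate}[\rm(a)]
  \item Every $\zeta\in\La(\bS)$ is a zero of $c$.
  \item Suppose that $\zeta\in\La(\bS)$ is a simple zero of $c$. Then there are a
   proper $A$-stable Levi subgroup $\bM\ge C_\bG(\bS)$, a character
   $\psi\in\Irr(\bM^F\rtimes\gen\al)$ with $\psi(\al)\ne0$, and
   $c'\in\cC(\bM)$ with $c'(q)=|\bM^F|/\psi(1)$, such that the value of the
   rational function $c/c'$ at $\zeta$ is a non-zero integer.
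 \end{enumerate}
\end{thm}

\begin{proof}
(1) \emph{The choice of $f$.} Let $\cS$ be the finite set of subtori of $\bS$ that
are identity components of intersections of kernels of weights of $\bS$ on the
Lie algebra of $\bG$. It is permuted by $F_0$. Below, $\bM$ denotes $\bG$ or the
centraliser of an $F_0$-stable member of $\cS$. These are finitely many $A$-stable
Levi subgroups.

Choose a multiple $n_0$ of $24\,o(\al)\,o(\tau)$ such that $F_0^{n_0}$ stabilises
every member of $\cS$, and such that the properties of the sets $\cC(\bM)$ hold
for $f\equiv1\pmod{n_0}$. We also require that $\zeta^{n_0}=1$ for all roots of
unity $\zeta$ that occur in $\La(\bS)$, in some $\La(Z^\circ(\bM))$, or as a zero
of a member of some $\cC(\bM)$. Fix a number field $E$ containing these roots of
unity, $q$, the coefficients of these polynomials, the eigenvalues of $F_0$ on the
character group of $\bS$, and the character values of the groups
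$\bM^F\rtimes\gen\al$.

Let $f\equiv1\pmod{n_0}$ be a large prime. Here and below, ``large'' refers only to
the finitely many data just fixed. We repeatedly use that the non-zero members of
a fixed finite subset of $E$ are units at all primes of large residue
characteristic. Note that $q^f\equiv q\pmod f$. This includes the case where $q$
is an integer multiple of $\sqrt2$ or $\sqrt3$, because $f\equiv1\pmod{24}$.
\smallskip

(2) \emph{The Glauberman lift.} Taking $f$th powers is an isomorphism from $A$ onto
$A^f=\gen{F_0^f}\times\gen\tau$. It identifies $\gen\al$ with $A^f/\gen{F^f}$. So
$\gen\al$ acts on $G_f=\bG^{F^f}$, and this extends its action on $G$, since
$f\equiv1\pmod{o(\al)}$. Put $\Ga_f=G_f\rtimes\gen\al$.

Now $F$ induces an automorphism $\sigma$ of order $f$ of $\bM^{F^f}\rtimes\gen\al$,
with fixed point subgroup $\bM^F\rtimes\gen\al$. This action is coprime, as
$|\bM^{F^f}|\equiv|\bM^F|\not\equiv0\pmod f$. The Glauberman correspondence
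\cite[Ch.~13]{Is} gives a bijection $\psi\mapsto\psi_f$ from
$\Irr(\bM^F\rtimes\gen\al)$ onto the set of $\sigma$-invariant irreducible
characters of $\bM^{F^f}\rtimes\gen\al$. It commutes with Galois automorphisms,
and
\begin{equation}   \label{eq:glaub}
 \psi_f\equiv\pm\psi\pmod f\qquad\text{on }\bM^F\rtimes\gen\al .
\end{equation}

Suppose that $\psi(\al)\ne0$. As $f$ is large, $\psi_f(\al)\ne0$. So $\psi_f$ is
irreducible on $\bM^{F^f}$, and $|\bM^{F^f}|=c'(q^f)\psi_f(1)$ for some
$c'\in\cC(\bM)$. Reducing modulo $f$ gives $|\bM^F|\equiv\pm c'(q)\psi(1)$. Since
$f$ is large and $c'(q)>0$, we conclude that
\begin{equation}   \label{eq:samepoly}
 c'(q)=|\bM^F|/\psi(1).
\end{equation}
Applying this to $\bM=\bG$, we obtain $c\in\cC(\bG)$ with
$c(q^f)=|G_f|/\chi_f(1)$ and $c(q)=|G|/\chi(1)$.
\smallskip

(3) \emph{An element of large prime order.} Let $\zeta\in\La(\bS)$. Since $F$ acts
on $\bS$ as $F_0^a$, there is an eigenvalue $\la$ of $F_0$ on the character group
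of $\bS$ with $\la^a=q\zeta^{-1}$. All conjugates of $\la$ have absolute value
greater than $1$. So the algebraic integer $(\la^f-1)/(\la-1)$ is not a unit; let
$\fr$ be a prime of $E$ dividing it, above the rational prime~$r$. If
$\la\equiv1\pmod\fr$, then $\fr$ divides both $f$ and $\la-1$, which is excluded
for large $f$. Hence $\la$ has order $f$ modulo $\fr$. Thus $r^{[E:\QQ]}>f$, so
$r$ is large as well, and
\begin{equation}   \label{eq:cong}
 q^f\equiv\zeta\pmod\fr .
\end{equation}
Since $|\bS^{F_0^f}|=|\det(F_0^f-1)|$ is divisible by $\la^f-1$, there is
$z\in\bS^{F_0^f}$ of order $r$. It lies in $G_f$ and is fixed by $\al$.
\smallskip

(4) \emph{We have $\chi_f(\al z)=\chi_f(\al)$.} We use restriction of scalars. On
$\bH=\bG^a$ define
$$\varphi(y_1,\ldots,y_a)=(y_2,\ldots,y_a,\tau^{-j}(y_1)),$$
and let $\tau$ and $F_0^f$ act diagonally. Then $F'=F_0^f\varphi^{-1}$ is a
Steinberg endomorphism of $\bH$, and
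$y\mapsto(y,F_0^f(y),\ldots,F_0^{(a-1)f}(y))$ is an isomorphism
$G_f\to\bH^{F'}$. As $\varphi^a\tau^j=1$, sending $F_0^f$ to $\varphi$ and $\tau$
to $\tau$ defines an action of $\gen\al=A^f/\gen{F^f}$ on $\bH$ by algebraic
automorphisms. It commutes with $F'$, and it induces the given action on~$G_f$.

A generic cocharacter of $\bS$ defines a parabolic subgroup $C_\bG(\bS)\bU$ of
$\bG$ with $\tau$-stable unipotent radical $\bU$. We have $C_\bU(\tau_{p'})=1$,
because $\bC\le C_\bG(\bS)$. Both $C_\bG(\bS)^a$ and $\bU^a$ are $\al$-stable, and
the former is $F'$-stable. Also $\tau_{p'}$ acts on $\bH$ as a power of
$\al_{p'}$. Finally, $\chi_f$ has the same field of values as $\chi$, and so it is
$r$-rational. Thus Proposition~\ref{prop:translate} applies to
$(z,\ldots,z)$, and gives
\begin{equation}   \label{eq:trans}
 \chi_f(\al z)=\chi_f(\al)\ne0 .
\end{equation}

By the Brauer--Nesbitt theorem, $r$ divides $|\Ga_f|/\chi_f(1)=o(\al)\,c(q^f)$.
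So $c(\zeta)\equiv0\pmod\fr$ by \eqref{eq:cong}. Since $r$ is large,
$c(\zeta)=0$. This proves~(a).
\smallskip

(5) \emph{A cyclic defect group.} Assume now that $\zeta$ is a simple zero of $c$.
Let $\bS_1\in\cS$ be defined by the weights that are trivial on $z$. As $r$ is
large, $z\in\bS_1$, and $\bM=C_\bG(z)=C_\bG(\bS_1)$ is a proper Levi subgroup
containing $C_\bG(\bS)$. The torus $\bS_1$ is stable under $F_0^f$, and hence
under $F_0$. So $\bM$ is one of the groups in~(1). Put
$$C=C_{\Ga_f}(z)=\bM^{F^f}\rtimes\gen\al ,$$
and let $D$ be the Sylow $r$-subgroup of $Z^\circ(\bM)^{F^f}$. Then
$z\in D\unlhd C$.

Let $B$ be the $r$-block of $\chi_f$. By \eqref{eq:trans} and Brauer's second main
theorem, some block of $C$ induces to $B$. Hence $D$ lies in a defect group $D_1$
of $B$. The Sylow $r$-subgroups of $\Ga_f$ are abelian \cite[Thm~25.14]{MT}, so
$|D_1|=c(q^f)_r$ by \cite{KM}.

Let $v$ be the valuation at $\fr$. By \eqref{eq:cong}, $v(q^f-\zeta')=0$ for all
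the roots of unity $\zeta'\ne\zeta$ in~(1). Therefore $v(|D_1|)=v(q^f-\zeta)$,
while $v(|D|)=m\,v(q^f-\zeta)$, where $m$ is the multiplicity of $\zeta$ as an
eigenvalue of $q^{-1}F$ on $Z^\circ(\bM)$. As $1\ne D\le D_1$, we get $m=1$ and
$D=D_1$. So $1$ is a simple eigenvalue of $F^f$ on the character group of
$Z^\circ(\bM)$ modulo $r$, and $D$ is cyclic. The $r'$-element $\al$ centralises
$z$, and hence $D$. Thus $C=C_{\Ga_f}(D)$. The group
$N=N_{\Ga_f}(D)=N_{\Ga_f}(\gen z)$ normalises $\bM$, and so $|N:C|\le|W|$.
\smallskip

(6) \emph{The character $\psi$.} The blocks $b$ of $C$ that induce to $B$ form one
$N$-orbit, and have the central defect group $D$. Let $\theta_b\in\Irr(b)$ be the
canonical character, and $e=|N_b:C|$ the inertial index. As $e\le|W|<r-1$, the
exceptional characters of $B$ are not $r$-rational, so $\chi_f$ is not
exceptional. By Dade's theorem \cite[Thm~1, Cor.~1.9]{Da},
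\begin{equation}   \label{eq:dade}
 \chi_f(zy)=\sum_b\pm\theta_b(y)\qquad\text{for all $r$-regular }y\in C .
\end{equation}

The automorphism $\sigma$ stabilises $B$, $C$ and $D$. It therefore permutes the
characters $\theta_b$. There are at most $|W|<f$ of them, so it fixes each one.
Write $\theta_b=(\psi_b)_f$ with $\psi_b\in\Irr(\bM^F\rtimes\gen\al)$. By
\eqref{eq:glaub}, \eqref{eq:trans} and \eqref{eq:dade},
$$\chi(\al)\equiv\sum_b\pm\psi_b(\al)\pmod f .$$
Since $\chi(\al)\not\equiv0\pmod f$, we may fix $b$ such that $\psi=\psi_b$ does not
vanish at $\al$. Let $c'\in\cC(\bM)$ be as in \eqref{eq:samepoly}.

Let $1_b$ be the block idempotent of $b$, in an $r$-modular system at $\fr$, and
consider the relative trace $t=\Tr_C^{\Ga_f}(z1_b)$. By \eqref{eq:dade}, the
central character of $\chi_f$ takes on $t$ the value
$$\pm\frac{|\Ga_f:C|\,\theta_b(1)}{\chi_f(1)}=\pm\frac{c(q^f)}{c'(q^f)}\,.$$
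As $D$ is the only defect group of $b$, the Brauer homomorphism maps $t$ to
$\Br_D(t)=\sum_{n\in N/C}(z1_b)^n$. On this element the central character of $b$
takes the value $e$. Since $b$ induces to $B$, we obtain
$$c(q^f)/c'(q^f)\equiv\pm e\pmod\fr .$$
In particular this quotient is a unit at $\fr$, so $\zeta$ is a simple zero of
$c'$ too. Now \eqref{eq:cong} gives $(c/c')(\zeta)\equiv\pm e\pmod\fr$. Both sides
lie in a finite set independent of $f$, so they are equal. This proves~(b).
\end{proof}

\subsection{Bounding the order of an $\ell$-element}

Let $\ell\ne p$ be a prime, and assume that $G$ is not of type $^2G_2$. Let $\nu$
be a valuation on $\overline\QQ$ with $\nu(\ell)=1$. There is a root of unity
$\zeta_0$ such that $s=\nu(q-\zeta_0)$ satisfies $s\ge1$, and $s\ge2$ if $\ell=2$.
(In the latter case $q$ is an odd integer and $\zeta_0=\pm1$.) Then
$s>1/(\ell-1)$, so every root of unity $\zeta\ne\zeta_0$ satisfies
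\begin{equation}   \label{eq:val}
 \nu(q-\zeta)=\nu(\zeta_0-\zeta)=
 \begin{cases}1/(\ell^i-\ell^{i-1})&\text{if $o(\zeta/\zeta_0)=\ell^i$},\\
  0&\text{otherwise.}\end{cases}
\end{equation}

We record two consequences for an $F$-stable torus $\bT$.
\begin{enumerate}[\rm(T1)]
 \item If $\zeta_0\notin\La(\bT)$ and $\nu(\mu(\bT))\ge3$, then
  $\dim\bT\ge\ell^3-1$.
 \item If $q^{-1}F$ acts on the cocharacter group of $\bT$ as a signed
  permutation, and $\bT^F$ has an element of order $\ell^2$, then
  $\zeta_0\in\La(\bT)$.
\end{enumerate}
The first follows by adding up the largest values in \eqref{eq:val}. For the
second, a cycle of length $e$ and sign $\eta$ contributes a cyclic direct factor
of order $q^e-\eta$ to $\bT^F$. If $\ell^2$ divides this order, then
$\nu(\zeta_0^e-\eta)>1/(\ell-1)$, and so $\zeta_0^e=\eta$.

Let $x$ generate the Sylow $\ell$-subgroup of $\gen\al\cap\Inn(G)$, and write
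$o(x)=\ell^k$. We view $x$ as an $F$-fixed element of the adjoint group of $\bG$.
As an algebraic automorphism lying in $A$, it is a power of $\tau_{p'}$.

\begin{prop}   \label{prop:order}
 Assume that $k\ge3$, and put $\delta=k+\nu(|Z|)-\nu(\mu(\bS))$. Then
 $\delta\le s$. If $\delta>0$ and $\zeta_0\notin\La(\bS)$, then
 $G=\SL_n(\eps q)$, $\zeta_0=\eps$ and
 $$k+\nu(|Z|)\le\nu\Big(\frac{q^n-\eps^n}{q-\eps}\Big).$$
\end{prop}

\begin{proof}
We work in the adjoint group, and keep the names $\bS$ and $\bC$ for the images of
these subgroups.
\smallskip

(1) Let $\bK=Z^\circ(C^\circ(x))$. Then $x$ is isolated in the Levi subgroup
$C(\bK)$, whose centre is $\bK$. The order $\iota$ of $x$ modulo $\bK$ is a power
of $\ell$. By the classification of isolated elements \cite{Bo}, it divides a
coefficient of the highest root of a simple component of $C(\bK)$, or is~$1$.
These coefficients are at most $6$, and $k\ge3$. So $\bK\ne1$, and $C(\bK)$ is a
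proper Levi subgroup.

Let $m\le3$ be the order of $\tau$ modulo inner automorphisms. Then
$\tau^m\in C^\circ(x)$ acts trivially on $\bK$. The torus $(\bK^\tau)^\circ$ lies
in $\bC$ and is centralised by $\bC\le C^\circ(x)$, so it lies in $\bS$. It
contains the image of the norm map $y\mapsto y\,\tau(y)\cdots\tau^{m-1}(y)$ on
$\bK$, and hence it contains $x^{\iota m}$. Therefore
\begin{equation}   \label{eq:iota}
 k\le\nu(\iota m)+\nu(\mu(\bS)),\qquad\text{and so}\qquad
 \delta\le\nu(\iota m|Z|).
\end{equation}
We may thus assume that $\ell$ divides $\iota m|Z|$. Then $F$ is a Frobenius map,
and one of the following three cases occurs.
\smallskip

(2) \emph{$G=\SL_n(\eps q)$ and $\tau$ is inner.} Here $\iota=m=1$, so
$\delta\le\nu(|Z|)\le\nu(q-\eps)\le s$. Lift $x$ to an $\ell$-element
$\hat x\in G$, and let $\hat\bK$ be the centre of $C_{\GL_n}(\hat x)$. On the
cocharacter group of $\hat\bK$, the map $q^{-1}F$ acts as $\eps$ times a
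permutation. So $\zeta_0\in\La(\hat\bK)$, by~(T2). Each cycle contributes an
eigenvalue $\eps$, and passing to the quotient $\bK\le\bS$ of $\hat\bK$ removes
just one eigenvalue, equal to~$\eps$.

Hence if $\zeta_0\notin\La(\bS)$, then $\zeta_0=\eps$ and there is a single cycle,
of length $e$ say. Then $\hat x$ is central in
$C_{\GL_n}(\hat x)^F\cong\GL_{n/e}((\eps q)^e)$. So the group $\gen{\hat x}Z$, of
order $\ell^k|Z|$, lies in a Coxeter torus of $G$, of order
$(q^n-\eps^n)/(q-\eps)$.
\smallskip

(3) \emph{Either $G=\SL_n(\eps q)$ and $\tau$ is not inner; or $\ell=2$, $\bG$ has
type $B_n$, $C_n$ or $D_n$, and neither $F$ nor $\tau$ induces triality.}
Let $V$ be the natural module. We first find an $\ell$-element $\hat x$ of
$\GL(V)$, $\Sp(V)$ or $\SO(V)$ that induces $x$ and is fixed by $F$ and $\tau$.

In type $A$, let $\gamma$ be the inverse transpose map, and let $\tau$ be induced
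by $\hat\tau\in\GL(V)\gamma$. Then $F(\hat\tau)$ is a scalar multiple of
$\hat\tau$. Since $\gamma$ inverts scalars, $\hat\tau^2$ is fixed by $F$, and we
take for $\hat x$ a suitable power of $\hat\tau^2$. In the other types, let $\tau$
be induced by an isometry $\hat\tau$ of $V$, and let $\hat x$ be the image of a
$2$-element of $G$ inducing~$x$. Up to sign it is a power of $\hat\tau$.

Let $V_\xi$ be the $\xi$-eigenspace of $\hat x$. Let $\bT$ be the torus of maps
acting on each $V_\xi$ by a scalar $t_\xi$, where $t_{\xi^{-1}}=t_\xi^{-1}$ and
$t_{\pm1}=1$. Then $\tau$ fixes $\bT$ pointwise, so $\bT$ maps with finite kernel
into $(\bK^\tau)^\circ\le\bS$. Also $q^{-1}F$ acts on its cocharacter group as a
signed permutation. The element of $\bT^F$ with $t_\xi=\xi$ for all $\xi\ne\pm1$
has the same order as $\hat x$. So $\zeta_0\in\La(\bS)$ by (T2), and
$k\le\nu(\mu(\bS))$. Thus $\delta\le\nu(|Z|)\le s$.
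\smallskip

(4) \emph{We have $\ell\le3$, and either $\bG$ is exceptional, or $\bG$ has type
$D_4$ and $F$ or $\tau$ induces triality.} Since $C(\bK)$ is proper, we have the
following upper bounds for $\iota\cdot m_\ell\cdot|Z|_\ell$.
$$\begin{array}{c|cccccc}
  & D_4& G_2& F_4& E_6& E_7& E_8\\ \hline
 \ell=2& 1\cdot1\cdot4& 1& 2\cdot1\cdot1& 2\cdot2\cdot1& 2\cdot1\cdot2& 4\cdot1\cdot1\\
 \ell=3& 1\cdot3\cdot1& 1& 1& 1\cdot1\cdot3& 3\cdot1\cdot1& 3\cdot1\cdot1
\end{array}$$
So $\delta\le s$ by \eqref{eq:iota}. We assume that $\zeta_0\notin\La(\bS)$ and
derive a contradiction.

If $\tau_p$ is not inner, then $m=p\ne\ell$. So $\bG$ has type $D_4$, or it has
type $E_6$ with $\ell=3$. In both cases $\iota=1$, and \eqref{eq:iota} gives
$\nu(\mu(\bS))\ge3$. This contradicts (T1), as $\dim\bS\le6$.

So $\tau_p$ is inner. Then it lies in $\bC$, and $\bS=Z^\circ(\bC)$. By
\cite[Thm~7.5]{St}, $\tau_{p'}$ normalises a Borel subgroup and a maximal torus
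$\bT_0$ of it. After conjugation we may thus write $\tau_{p'}=t\gamma$, with
$\gamma$ a graph automorphism of order $m$ and $t\in(\bT_0^\gamma)^\circ\le\bC$.
Now $x$ is a power of $\tau_{p'}^m=t^m$, and so $x\in Z(\bC)$.

Let $V$ be the reflection representation of the Weyl group $W_\bC$ of $\bC$, and
let $\phi$ be the map induced by $q^{-1}F$ on $V$. No positive exterior power of
$V$ has non-zero $W_\bC$-invariants, so the average of
$\det(1-\zeta_0^{-1}w\phi)$ over $w\in W_\bC$ is $1$. Hence $\bC$ has an
$F$-stable maximal torus $\bT$ with $\zeta_0\notin\La(\bT)$. As $x\in\bT^F$, (T1)
forces $\ell=2$ and $\dim\bT\ge7$.

Thus $\bG$ has type $E_7$ or $E_8$, and $\bT$ is a maximal torus of the adjoint
group. Since $-1\in W$, the map $w=\zeta_0q^{-1}F$ on the cocharacter group $Y$ of
$\bT$ lies in $W$. It has no eigenvalue $1$, and by \eqref{eq:val} its
characteristic polynomial is divisible by the product $\Phi_2\Phi_4\Phi_8$ of
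cyclotomic polynomials.

In type $E_7$ this gives $|\bT^F|_2=8$. The corresponding torus of $G$ has the
same order, and it contains a preimage of $x$ and the group $Z$ of order $2$. So
$o(x)\le4$.

In type $E_8$ the characteristic polynomial is $\Phi_2^2\Phi_4\Phi_8$, so
$|\bT^F|_2=|Y/(w-1)Y|=16$. The group $Y/(w-1)Y$ is isomorphic to the group of fixed
points of $w$ on $Y\otimes\CC^\times$. The stabiliser in $W$ of such a point is a
reflection subgroup containing $w$, so it has full rank. The point is therefore
isolated in $E_8(\CC)$, and has order at most $6$. Thus $Y/(w-1)Y$ has exponent
dividing $4$. Since $F\equiv w\pmod4$ on $Y$, the group $\bT^F\cong Y/(F-1)Y$ has
a quotient of order $16$ and exponent dividing $4$. Again $o(x)\le4$.

In both types this contradicts $k\ge3$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem C]
By Theorem~\ref{thm:generic}(a) and \eqref{eq:poly}, $\mu(\bS)$ divides
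$c(q)=|G|/\chi(1)$. The exponent of $\bS^F$ divides $\mu(\bS)$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
Suppose that Theorem~B is false. By Theorem~\ref{thm:MNT}(a), there is a nearly
simple triple $(H,h,\chi)$ for which \eqref{eq:ns} fails at some prime $\ell$,
while Theorem~B holds for all normal subgroups of index less than $|H:Z(H)|$ in
all finite groups. By Theorem~\ref{thm:MNT}(b) and the classification,
$L=[H,H]$ is a central quotient of a group $G=\bG^F$ as above, in characteristic
$p\ne\ell$ and not of type $^2G_2$.

Let $\al\in\Aut(G)$ be induced by $h$. The inflation of $\chi_L$ to $G$ extends to
$\Ga=G\rtimes\gen\al$, and we call an extension $\chi$ again. By Schur's lemma, the
matrices representing $h$ and $\al$ differ by a scalar, so $\chi(\al)\ne0$. Take
$c$ as in Theorem~\ref{thm:generic}, and $k$, $s$, $\zeta_0$, $\delta$ as in the
preceding subsection. The failure of \eqref{eq:ns} at $\ell$ means that
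\begin{equation}   \label{eq:fail}
 \nu(c(q))<k+\nu(|Z|)=\nu(\mu(\bS))+\delta .
\end{equation}
By Lemma~\ref{lem:small} we have $k\ge3$, so Proposition~\ref{prop:order} applies.

By Theorem~\ref{thm:generic}(a), we can write
$c(X)=c_1(X)\prod_{\zeta\in\La(\bS)}(X-\zeta)$ with $c_1$ of the
form~\eqref{eq:poly}. Then \eqref{eq:fail} gives $0\le\nu(c_1(q))<\delta\le s$.
Hence $\delta>0$, and $\zeta_0$ is not a zero of $c_1$.

Suppose first that $\zeta_0\notin\La(\bS)$, so that $c(\zeta_0)\ne0$. By
Proposition~\ref{prop:order}, $G=\SL_n(\eps q)$ and $\zeta_0=\eps$. Then $t=1$ in
\eqref{eq:hook}, and $(q^n-\eps^n)/(q-\eps)$ divides $c(q)$. The inequality in
Proposition~\ref{prop:order} now contradicts \eqref{eq:fail}.

So $\zeta_0\in\La(\bS)$, and $\zeta_0$ is a simple zero of $c$. Let $\bM$, $\psi$
and $c'$ be as in Theorem~\ref{thm:generic}(b). The function $c/c'$ is a constant
times a product of integral powers of $X$ and of factors $X-\zeta$, with roots of
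unity $\zeta\ne\zeta_0$. By \eqref{eq:val}, its values at $q$ and at $\zeta_0$ have
the same valuation. The latter value is an integer, so
\begin{equation}   \label{eq:compare}
 \nu(c'(q))\le\nu(c(q)).
\end{equation}

Put $\Ga_1=\bM^F\rtimes\gen\al$ and $N=C_\Ga(G)$. Then $N$ is abelian, because $Z$
is central in $N$ and $N/Z$ is cyclic. If $y\al^i\in N$ with $y\in G$, then
conjugation by $y$ is an algebraic automorphism of $\bG$ lying in $A$, and hence a
power of $\tau$. So $y\in C_\bG(\bS)\le\bM$. This shows that $N\le\Ga_1$.

As $\bM$ is proper, $|\Ga_1:N|<|\Ga:N|=|H:Z(H)|$. Therefore Theorem~B applies to
$N\unlhd\Ga_1$ and $\psi$. It shows that $o(\al)=o(\al N)$ divides
$$\frac{|\Ga_1:N|}{\psi(1)}=\frac{|\Ga:N|}{\chi(1)}\cdot\frac{c'(q)}{c(q)}\,.$$
By \eqref{eq:compare}, the $\ell$-part of $o(hZ(H))=o(\al)$ divides
$|H:Z(H)|/\chi(1)$. So \eqref{eq:ns} holds at $\ell$ after all. This contradiction
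proves Theorem~B, and Theorem~A follows on taking $N=1$.
\end{proof}

\end{document}
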